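\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\PP}{\mathbf P}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks

\title[On the Kazdan--Warner problem for $Q$-curvature]{On the Kazdan--Warner problem for $Q$-curvature on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which functions on a closed, connected manifold $M$ of dimension $n\geq3$ are fourth-order $Q$-curvatures of Riemannian metrics. If $n\neq4$, then every smooth function is. In particular, every closed three-manifold, including the torus, carries a metric of constant positive $Q$-curvature. If $n=4$, the same conclusion holds exactly when some metric satisfies $\int_M|W|^2d\mu<32\pi^2\chi(M)$; otherwise a non-zero function is a $Q$-curvature if and only if it is negative somewhere. For the GJMS operator of order $2m\geq 6$, we show that every smooth function is a $Q$-curvature when $n=2m$, when $n>2m$ and $m$ is even, and when $n=2m-1$ and $m$ is odd. A trichotomy of Kazdan--Warner type is obtained for all $m\geq2$ and $n\geq 2m-1$.
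\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected manifold of dimension $n$ and let $m\geq2$ be an integer with $n\geq 2m-1$. Given $f\in C^\infty(M)$, we look for a smooth Riemannian metric $g$ solving
\begin{equation}\label{eq-MAIN}
Q^{2m}_g=f\quad\text{on } M.
\end{equation}
Here $Q_g^{2m}$ is Branson's $Q$-curvature \cite{Branson}. It is attached to the GJMS operator $\PP^{2m}_g=(-\Delta_g)^m+\cdots$ of \cite{GJMS} through
\[
\PP_g^{2m}(1)=\frac{n-2m}{2}\,Q_g^{2m},
\]
and it is defined by continuation in $n$ when $n=2m$. On the round sphere it equals $\Gamma(n/2+m)/\Gamma(n/2-m+1)$, which is positive in our range. The most studied case is $m=2$, where $\PP^4_g$ is the Paneitz operator and
\begin{equation}\label{eq-Q4}
Q^4_g=-\Delta_g J-2|A|^2+\frac n2J^2,\qquad J=\frac{R_g}{2(n-1)},\qquad A=\frac{\Ric_g-Jg}{n-2}.
\end{equation}

Within a fixed conformal class, \eqref{eq-MAIN} is a semilinear equation. For $n=3$ and $m=2$, for instance, the metric $v^{-4}g$ solves \eqref{eq-MAIN} when
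\[
\PP^4_g(v)=-\tfrac12 f v^{-7}.
\]
On the round sphere such equations are very rigid. Hang and Yang \cite{HangYang20} conjectured that, for constant $f>0$, a small linear perturbation of the last equation on $\Sp^3$ leaves only constant solutions. This was proved by Zhang \cite{Zhang}. Hyder and Ng\^o \cite{HyderNgo} extended it to odd $n<2m$ and, using the positivity of the $Q$-curvature, derived sharp Sobolev inequalities for $n=2m-1$. For rigidity on Einstein manifolds, see V\'etois \cite{Vetois} and Lin and Wu \cite{LinWu}.

On general manifolds of dimension $n\ne4$, the main existence theorems for constant positive $Q^4$-curvature are those of Hang and Yang \cite{HangYang3,HangYang5} and Gursky and Malchiodi \cite{GM}; see also \cite{Lin} for connected sums and \cite{Li} for recent progress. They start from a metric with $Q^4_g\geq0$, $Q^4_g\not\equiv0$, and positive Yamabe invariant. The last condition is a strong restriction on $M$ \cite{SY,GL}. This leads to the following problem.

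\smallskip
\noindent\textbf{The Kazdan--Warner problem for $Q$-curvature.} \textit{Which closed manifolds admit metrics of positive, or constant positive, $Q$-curvature? More generally, for which $f$ is \eqref{eq-MAIN} solvable?}
\smallskip

For scalar curvature, the second question is answered by the trichotomy of Kazdan and Warner \cite{KW1,KW2}. For $Q^4$, the study of \eqref{eq-MAIN} through its linearization goes back to Chang, Gursky, and Yang \cite{CGY}. The closest work to ours is that of Lin and Yuan \cite{LY}. They solved \eqref{eq-MAIN} for every $f$, provided that $M$ already carries a metric with $Q^4\equiv 0$ at which the linearization is surjective. They also found evidence that $Q^4\geq0$ behaves like non-negative scalar curvature: a metric with $Q^4\geq0$ on the torus $T^n$ is flat if it is close to a flat metric, or if it is locally conformally flat, or if $n=4$. The local theory was extended to other conformally variational invariants by Case, Lin, and Yuan \cite{CLY}.

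Our main result shows that the four-dimensional obstruction is the only one.

\begin{theorem}\label{thm-main}
Let $M$ be a closed, connected manifold of dimension $n\geq 3$. Assume one of the following:
\begin{enumerate}
\item $m=2$ and $n\neq4$;
\item $m$ is even and $n>2m$;
\item $m\geq3$ is odd and $n=2m-1$;
\item $m\geq3$ and $n=2m$.
\end{enumerate}
Then every $f\in C^\infty(M)$ is the $Q^{2m}$-curvature of a smooth metric on $M$.
\end{theorem}

Some comments are in order.
\begin{itemize}
\item Every closed three-manifold carries a metric with $Q^4\equiv15/8$, the value on the unit sphere. Thus the topological content of the hypotheses in \cite{HangYang3,HangYang5,GM} disappears if the Yamabe invariant is not assumed positive.
\item The torus $T^n$, $n\geq3$, carries a metric with $Q^4>0$ if and only if $n\neq4$. Hence the rigidity theorems of \cite{LY} have no global version in any other dimension.
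\item Case (4) concerns the critical $Q$-curvature. In dimensions two and four its sign is restricted by the Gauss--Bonnet formula. From dimension six on there is no restriction.
\end{itemize}

Theorem \ref{thm-main} combines constructions of metrics with $Q^{2m}>0$ with the following result, which holds in our whole range.\begin{theorem}\label{thm-tri}
Let $m\geq2$ and $n\geq2m-1$. The set of $f\in C^\infty(M)$ for which \eqref{eq-MAIN} is solvable is one of the following:
\begin{enumerate}
\item[(i)] all functions;
\item[(ii)] the functions that are negative somewhere, together with $0$;
\item[(iii)] the functions that are negative somewhere.
\end{enumerate}
Case {\rm(i)} occurs if and only if $M$ carries a metric with $Q^{2m}>0$. Moreover, if $f<Q^{2m}_g$ on $M$, then $g$ is a $C^{m-1}$-limit of solutions to \eqref{eq-MAIN}.
\end{theorem}

In the exceptional dimension, case (i) is detected by the Weyl tensor $W$, whose norm is $|W|^2=W_{ijkl}W^{ijkl}$.

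\begin{theorem}\label{thm-four}
Let $n=4$ and $m=2$. Then case {\rm(i)} occurs if and only if
\[
\inf_g\int_M|W_g|^2d\mu_g<32\pi^2\chi(M).
\]
\end{theorem}

Let us describe the proofs. For Theorem \ref{thm-tri}, we add to the metric rapidly oscillating, transverse, trace-free waves. They lower the $Q$-curvature by any prescribed amount in a weak norm, and a conformal change removes the error. The cokernel in this last step is absorbed by the amplitudes of the waves, so no non-degeneracy assumption is needed. This is in the spirit of Lohkamp's work on scalar curvature \cite{Lohkamp} and of the averaging of gravitational waves \cite{Isaacson}. The use of diffeomorphisms to rearrange $f$ is taken from \cite{KW2}.

Raising the $Q$-curvature requires metrics far from the flat ones. For $n\geq5$ we insert into $M$ a long cylinder over a negative Einstein hypersurface. For $n=3$ this produces the wrong sign, because the conformal exponent is negative. There we start from a hyperbolic knot complement, turn its cusp into a flat cylinder, flare the cylinder out to a flat plane times a circle, and close the plane by a large sphere. The use of hyperbolic structures to produce metrics on all three-manifolds has a precedent in Brooks' work on negative Ricci curvature \cite{Brooks}.

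We do not know whether case (i) always occurs when $m\geq3$ is odd and $n>2m$, or when $m\geq4$ is even and $n=2m-1$. The range $n<2m-1$ is not treated.

The paper is organized as follows.

\tableofcontents

\section{Some preliminary results}

From now on we drop the superscript $2m$, assume $m\geq2$ and $n\geq2m-1$, and write
\[
c:=\frac{n-2m}2,\qquad \PP^0_g:=\PP_g-cQ_g .
\]

\subsection{Basics of GJMS operators}\label{subsec-basic}

The facts in this subsection and the next can be found in \cite{GJMS,Branson,GZ,FG02,FG}. Put $e(v):=(1+cv)^{1/c}$ if $c\neq0$ and $1+cv>0$, and $e(v):=\exp v$ if $c=0$. Then
\begin{equation}\label{eq-conf}
\PP_gv+Q_g=Q_{\widehat g}\;e(v)^{c+2m},\qquad \widehat g=e(v)^2g .
\end{equation}
For $c\ne0$ and $u=1+cv$, this reads
\begin{equation}\label{eq-conf-u}
\PP_gu=c\,Q_{\widehat g}\,u^{\frac{n+2m}{n-2m}},\qquad \widehat g=u^{2/c}g.
\end{equation}
In particular $Q_{\lambda^2g}=\lambda^{-2m}Q_g$ for constants $\lambda>0$.

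Both $Q_g$ and $\PP_g$ are natural. In coordinates, $Q_g$ is a universal sum of monomials
\[
a(g)\,\partial^{\alpha_1}g\cdots\partial^{\alpha_l}g
\]
with $a$ smooth and with $2m$ derivatives in total. The same holds for $\PP^0_gv$, with an additional factor $\partial^\beta v$, $|\beta|\geq1$, included in the count. The operator $\PP_g^0$ is self-adjoint and has the form $d^*S_gd$ with $S_g$ natural. After integration by parts,
\begin{equation}\label{eq-energy}
\int_Mz\,\PP^0_gv\,d\mu_g=\int_M\mathcal E_g(v,z),
\end{equation}
where $\mathcal E_g$ is a natural density. In coordinates it is a sum of monomials
\[
a(g)\,\partial^{\alpha_1}g\cdots\partial^{\alpha_l}g\;\partial^\beta v\,\partial^\gamma z,\qquad 1\leq|\beta|,|\gamma|\leq m,
\]
again with $2m$ derivatives in total.

\subsection{The Poincar\'e metric}\label{subsec-Poincare}

Let $g_+=r^{-2}(dr^2+g_r)$, with $g_0=g$, be the even formal solution of $\Ric(g_+)+ng_+=0$. If $n$ is even, the equation holds modulo $O(r^{n-2})$. Put $w:=\log(d\mu_{g_r}/d\mu_g)$. In our range, $g_r$ is determined through the order $r^{2m-2}$ and $w$ through the order $r^{2m}$. With $'=\partial_r$, their coefficients obey the recursions given by
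\begin{gather}
rg_r''+(1-n)g_r'-2w'g_r-rg_r'g_r^{-1}g_r'+rw'g_r'-2r\Ric(g_r)=0,\label{eq-E1}\\
w''-\frac{w'}r=-\frac14|g_r'|_{g_r}^2.\label{eq-E2}
\end{gather}
Define
\[
\mathcal BU:=r^{-c-2}\big(\Delta_{g_+}+c(n-c)\big)(r^cU)=U''+\frac{1-2m}rU'+w'\Big(U'+\frac crU\Big)+\Delta_{g_r}U
\]
and $\gamma_m:=(-1)^m4^{1-m}((m-1)!)^{-2}$. For each function $v$ there are unique even polynomials $U$ and $V$ in $r$, of degree at most $2m-2$, with $U|_{r=0}=v$ and $V|_{r=0}=0$, such that $\mathcal BU$ and $\mathcal BV+w'/r$ are $O(r^{2m-2})$. They satisfy
\begin{align}
\mathcal BU&=\gamma_m r^{2m-2}\,\PP_gv+O(r^{2m}),\label{eq-defP}\\
\mathcal BV+w'/r&=\gamma_mr^{2m-2}\,Q_g+O(r^{2m}).\label{eq-defQ}
\end{align}

\subsection{Plane waves}

We write $g_E$ for the Euclidean metric, $[r^j]F$ for the coefficient of $r^j$ in $F$, and $(b)_j:=b(b+1)\cdots(b+j-1)$. The Chu--Vandermonde identity gives
\begin{equation}\label{eq-Vandermonde}
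[x^j]\Big(\sum_{i\leq j}\frac{x^i}{i!\,(b)_i}\Big)^2=\frac{(2b+j-1)_j}{j!\,(b)_j^2}\qquad\text{if }(b)_j\neq0.
\end{equation}

\begin{lemma}\label{lem-wave}
There is $\kappa=\kappa(n,m)>0$ with the following property. Let $\xi\in\R^n\setminus\{0\}$ and let $H$ be a symmetric matrix with $\tr H=0$ and $H\xi=0$. Then the $Q$-curvature of $g_E+\ve H\cos(\xi\cdot x)$ is $O(\ve^2)$, and its mean over a period is
\[
-\kappa|\xi|^{2m}|H|^2\ve^2+O(\ve^3).
\]
\end{lemma}

\begin{proof}
By scaling, let $|\xi|=1$. The linearized Ricci tensor in the direction $h=H\cos(\xi\cdot x)$ is $h/2$. Hence \eqref{eq-E1} gives, through the order $r^{2m-2}$,
\begin{equation}\label{eq-phi}
g_r=g_E+\ve\phi(r)h+O(\ve^2),\qquad \phi(r)=\sum_{i\leq m-1}\frac{(r^2/4)^i}{i!\,(1-n/2)_i},
\end{equation}
where $\phi$ is the truncated even solution of $r\phi''+(1-n)\phi'=r\phi$. By \eqref{eq-phi} and \eqref{eq-E2} we have $w=O(\ve^2)$ and
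\[
4m(m-1)\,[r^{2m}]w=-\frac{\ve^2}4|h|^2\,[r^{2m-2}](\phi')^2+O(\ve^3).
\]
It follows that $V$ and $Q$ in \eqref{eq-defQ} are $O(\ve^2)$. We take the mean of the coefficient of $r^{2m-2}$ in \eqref{eq-defQ}. The expression $V''+(1-2m)V'/r$ has no such coefficient, and $\Delta_{g_E}V$ has mean zero. So $\gamma_mQ$ and $2m[r^{2m}]w$ have the same mean, up to $O(\ve^3)$.

It remains to see that $[r^{2m-2}](\phi')^2$ has the sign $(-1)^m$ of $\gamma_m$. Since
\[
\phi'(r)=\frac r{2-n}\sum_{i\leq m-2}\frac{(r^2/4)^i}{i!\,(2-n/2)_i},
\]
formula \eqref{eq-Vandermonde} with $b=2-n/2$ and $j=m-2$ shows that this coefficient is a positive multiple of $\prod_{i=m+1}^{2m-2}(i-n)$. Each of these $m-2$ factors is negative.
\end{proof}

For $m=2$, the proof gives $\kappa=1/(4(n-2)^2)$, as can also be read off from \eqref{eq-Q4}.

\subsection{Spreading positivity}

The next lemma is a version of Hopf's exponential barrier.

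\begin{lemma}\label{lem-barrier}
Let $\Omega$ be $M$ or a connected open subset with smooth boundary, let $O\subset\Omega$ be open and non-empty, and let $g$ be a $C^{2m}$ metric on $\overline\Omega$. There is $\zeta\in C^\infty(M)$, positive in $\Omega$ and zero elsewhere, such that
\[
(-1)^m\PP_{\widetilde g}\,\zeta>0\quad\text{in }\Omega\setminus O
\]
for every metric $\widetilde g$ that is sufficiently close to $g$ in $C^{2m}(\overline\Omega)$.
\end{lemma}

\begin{proof}
Take a Morse function $\psi$ on $\overline\Omega$ which is positive in $\Omega$ and satisfies $\psi=0$, $d\psi\neq0$ on $\partial\Omega$. After composing with a diffeomorphism compactly supported in $\Omega$, its finitely many critical points lie in $O$. For $\zeta=\exp(-K/\psi)$ we have, uniformly in $\Omega$ and in $\widetilde g$ near $g$,
\[
(-1)^m\PP_{\widetilde g}\,\zeta=K^{2m}\psi^{-4m}\zeta\,\big(|d\psi|_{\widetilde g}^{2m}+O(K^{-1})\big).
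\]
Since $d\psi\neq0$ on the compact set $\overline\Omega\setminus O$, it suffices to take $K$ large.
\end{proof}

\begin{lemma}\label{lem-spread}
If $M$ has a $C^{2m}$ metric $g$ with $0\not\equiv Q_g\geq0$, then it has a smooth metric with $Q>0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem-barrier} with $\Omega=M$ and $\overline O\subset\{Q_g>0\}$. For $v=(-1)^m\ve\zeta$ and small $\ve>0$, the left-hand side of \eqref{eq-conf} is positive on $M$. The condition $Q>0$ is open in $C^{2m}$, so we can then smooth the metric.
\end{proof}

\section{Lowering the $Q$-curvature}

Our goal here is Theorem \ref{thm-tri}. We fix a smooth metric $g$ and an exponent $q>n$ with conjugate $q'$. The space $W^{-m,q}$ is the dual of $W^{m,q'}(M)$ with respect to $d\mu_g$. By Sobolev's embedding, $W^{m,q}\subset C^{m-1}$, and multiplication by an element of $W^{m,q}$ is bounded on $W^{m,q'}$, hence on $W^{-m,q}$.

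Choose finitely many smooth functions $\chi_i$ with $\sum\chi_i^2=1$, each supported in a coordinate ball, and let $\psi_i$ be a coordinate function on that ball. After multiplying the $\psi_i$ by constants, we may assume that the ranges of the functions $|d\psi_i|$ on the supports of the $\chi_i$ are pairwise disjoint. Then $d(\psi_i\pm\psi_j)\neq0$ on the common support of $\chi_i$ and $\chi_j$ if $i\neq j$. As $n\geq3$, on each ball there is a smooth symmetric tensor $B_i$ with
\[
\tr_gB_i=0,\qquad B_i(\nabla\psi_i,\cdot)=0,\qquad \kappa|d\psi_i|^{2m}|B_i|^2=1.
\]
For a smooth function $\rho>0$ and large $k$, set
\[
g_k=g_k[\rho]:=g+h_k,\qquad h_k:=k^{-m}\sqrt\rho\,\sum_i\chi_iB_i\cos(k\psi_i),\qquad \mathcal J_k:=\frac{d\mu_{g_k}}{d\mu_g}.
\]

\begin{lemma}\label{lem-osc}
As $k\to\infty$,
\[
\|\mathcal J_kQ_{g_k}-(Q_g-\rho)\|_{W^{-m,q}}+\|\mathcal J_k\PP^0_{g_k}-\PP^0_g\|_{W^{m,q}\to W^{-m,q}}=O(k^{-1}).
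\]
The estimate is uniform when $\sqrt\rho$ ranges over a bounded subset of $C^\infty(M)$.
\end{lemma}

\begin{proof}
We work in coordinates, with a fixed partition of unity. If $b$ and $\Phi$ are smooth and $d\Phi\neq0$ on the support of $b$, then integration by parts gives
\begin{equation}\label{eq-nonstat}
\Big|\int b\,e^{ik\Phi}y\,dx\Big|\leq Ck^{-l}\|y\|_{W^{l,1}}.
\end{equation}
In particular $\|be^{ik\Phi}\|_{W^{-m,q}}=O(k^{-m})$.

Expand $\mathcal J_kQ_{g_k}$ in powers of $h_k$ and its derivatives. A term of degree $d$ in which the factors $h_k$ carry $s\leq2m$ derivatives is pointwise $O(k^{s-dm})$. So the remainder of degree $d\geq3$ is $O(k^{-m})$.

The part of degree one is a sum of terms $k^{j-m}be^{\pm ik\psi_i}$ with $j\leq2m$, whose norms in $W^{-m,q}$ are $O(k^{j-2m})$. For $j=2m$, all derivatives fall on the cosine. These terms are therefore the same as for a plane wave on the constant metric $g(x)$, and their sum vanishes by Lemma \ref{lem-wave}.

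In the part of degree two, up to a pointwise error $O(k^{-1})$, all $2m$ derivatives again fall on the cosines. Terms with the phases $\pm2k\psi_i$ and $\pm k(\psi_i\pm\psi_j)$, $i\neq j$, are $O(k^{-m})$ in $W^{-m,q}$. By Lemma \ref{lem-wave}, the remaining terms add up to
\[
-\rho\sum_i\chi_i^2\,\kappa|d\psi_i|^{2m}|B_i|^2=-\rho .
\]
This proves the first estimate.

For the second, expand $\mathcal E_{g_k}(v,z)-\mathcal E_g(v,z)$ in the same way. Now $s\leq2m-2$, so the terms of degree $d\geq2$ have coefficients $O(k^{-2})$. Those of degree one have the form
\[
k^{j-m}be^{\pm ik\psi_i}\,\partial^\beta v\,\partial^\gamma z,\qquad j\leq2m-|\beta|-|\gamma|.
\]
By \eqref{eq-nonstat} with $l=m-\max\{|\beta|,|\gamma|\}$, their integrals are bounded by
\[
Ck^{-\min\{|\beta|,|\gamma|\}}\|v\|_{W^{m,q}}\|z\|_{W^{m,q'}}.
\]
Since $|\beta|,|\gamma|\geq1$, the lemma follows from \eqref{eq-energy}.
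\end{proof}

We now correct $g_k$ to an exact solution.

\begin{proposition}\label{prop-lower}
Let $f_\infty$ be smooth with $f_\infty<Q_g$ on $M$. Let $f_k$ be smooth, uniformly bounded functions converging to $f_\infty$ almost everywhere. Then for large $k$ there are smooth metrics $\widehat g_k$ with $Q_{\widehat g_k}=f_k$, and $\widehat g_k\to g$ in $C^{m-1}$.
\end{proposition}

\begin{proof}
The operator $\mathcal L:=\PP^0_g-2mf_\infty$ is elliptic and self-adjoint. Let $\mathcal K\subset C^\infty(M)$ be its kernel, with a fixed norm $|\cdot|$, and let $\Pi$ be the $L^2$-projection onto $\mathcal K$. Then $\mathcal L$ is an isomorphism from $X:=W^{m,q}\cap\ker\Pi$ onto $W^{-m,q}\cap\ker\Pi$.

Let $v\in X$ and $\eta\in\mathcal K$ satisfy $\|v\|,|\eta|\leq\delta$. For small $\delta$, the function $\rho=Q_g-f_\infty-\eta$ is positive, and we take $g_k=g_k[\rho]$. By \eqref{eq-conf}, the metric $e(v)^2g_k$ has $Q$-curvature $f_k$ exactly when
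\[
F_k(v,\eta):=\mathcal J_k\PP^0_{g_k}v+(1+cv)\mathcal J_kQ_{g_k}-\mathcal J_kf_k\,e(v)^{c+2m}=0 .
\]
Note that $\mathcal J_kf_k\to f_\infty$ in $L^q$. By Lemma \ref{lem-osc}, the maps $F_k$, with values in $W^{-m,q}$, converge uniformly, together with their derivatives in $v$, to
\[
\PP^0_gv+(1+cv)(f_\infty+\eta)-f_\infty e(v)^{c+2m}.
\]
Since $e(v)^{c+2m}=1+(c+2m)v+O(v^2)$, we can write $F_k=\mathcal Lv+\eta+R_k(v,\eta)$ with
\begin{equation}\label{eq-Rk}
\|R_k\|\leq C(\|v\|^2+|\eta|^2)+o(1),\qquad\|D_vR_k\|\leq C\delta+o(1).
\end{equation}

Fix $\delta$ small and let $k$ be large. By the contraction principle, the equation
\[
v=-\mathcal L^{-1}(1-\Pi)R_k(v,\eta)
\]
has a unique solution $v(\eta)$ with $\|v(\eta)\|\leq\delta$, and it is continuous in $\eta$. By \eqref{eq-Rk}, the map $\eta\mapsto-\Pi R_k(v(\eta),\eta)$ sends the ball $|\eta|\leq\delta$ into itself. Brouwer's theorem gives a fixed point $\eta_k$. With $v_k=v(\eta_k)$ we then have $F_k(v_k,\eta_k)=0$.

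This is a semilinear elliptic equation with smooth coefficients for the small continuous function $v_k$, so $v_k$ is smooth. Finally, \eqref{eq-Rk} and the smallness of $\delta$ give $\|v_k\|+|\eta_k|\to0$. As $h_k\to0$ in $C^{m-1}$, we obtain $e(v_k)^2g_k\to g$ in $C^{m-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tri}]
The last assertion is Proposition \ref{prop-lower} with $f_k=f$. We claim next that \eqref{eq-MAIN} is solvable whenever
\begin{equation}\label{eq-min}
\min_Mf<\min_MQ_g\quad\text{for some metric }g .
\end{equation}
Let $f$ attain its minimum at $x_0$. Since $M$ is connected, it has a Morse function whose only local minimum is $x_0$. The time-$k$ maps $\Phi_k$ of its negative gradient flow converge to $x_0$ almost everywhere. Proposition \ref{prop-lower}, with $f_k=f\circ\Phi_k$ and $f_\infty\equiv f(x_0)$, gives a metric with $Q$-curvature $f\circ\Phi_k$. Its push-forward under $\Phi_k$ solves \eqref{eq-MAIN}.

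If $f$ is negative somewhere, then \eqref{eq-min} holds for a large multiple of any metric. If some metric has $Q>0$, then for any $f$ it holds for a small multiple of that metric, and we are in case (i). If no metric has $Q>0$, then by Lemma \ref{lem-spread} the only possible non-negative $Q$-curvature is $0$, and we are in case (ii) or (iii).
\end{proof}

\section{Positive $Q$-curvature in dimension three}

Throughout this section $n=3$ and $m=2$. By \eqref{eq-conf-u}, the metric $u^{-4}g$ has $Q\geq0$ exactly where $\PP_gu\leq0$. By \eqref{eq-Q4}, a hyperbolic metric has $Q=15/8$, and the product of a surface of Gauss curvature $K$ with a line has
\begin{equation}\label{eq-product}
Q=-\frac12\Delta K-\frac98K^2 .
\end{equation}

\begin{proposition}\label{prop-three}
Every closed, connected three-manifold carries a metric with $Q>0$.
\end{proposition}

We prepare three pieces. A hyperbolic cusp is a flat cylinder with the conformal factor $u=\sqrt t$, and the first piece makes this factor eventually constant.

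\begin{lemma}\label{lem-flatten}
Let $t_0>0$. There are smooth positive functions $u_j$ on $[t_0,\infty)$, each constant for large $t$, such that $u_j\to\sqrt t$ in $C^\infty([t_0,t_0+1])$ and
\[
|u_j'|+|u_j''|+|u_j'''|\leq-C_j\,u_j''''\quad\text{on }[t_0,\infty)
\]
for some constants $C_j>0$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $y_j(t)=\frac{15}{16}t^{-7/2}\chi(t/j)$ and define $u_j$ by
\[
u_j(t_0)=\sqrt{t_0},\qquad u_j'(t)=\frac12\int_t^\infty(s-t)^2y_j(s)\,ds .
\]
Then $u_j''''=-y_j$. Without the cut-off the formula gives $\sqrt t$, so the convergence follows by dominated convergence. The inequality holds because $y_j$ is non-increasing and has bounded support.
\end{proof}

The second piece opens a nearly flat cylinder into a Euclidean plane.

\begin{lemma}\label{lem-flare}
There are $C^5$ metrics $\sigma_\delta=e^{2\omega_\delta(t)}(dt^2+d\theta^2)$ on $[t_0,\infty)\times\R/2\pi\Z$, $\delta>0$, such that:
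\begin{enumerate}
\item $\sigma_\delta+dz^2$ has $Q\geq0$;
\item $\omega_\delta\to0$ in $C^5$ on compact intervals as $\delta\to0$;
\item $\omega_\delta'=1$ for large $t$, so that the end of $\sigma_\delta$ is the exterior of a disc in $\R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\overline\lambda(\tau)=-3\log(\delta-\tau)$ solves $\overline\lambda''=3(\delta-\tau)^4e^{2\overline\lambda}$ on $[-1,0]$. Write $\tau_-=\max\{-\tau,0\}$ and let $\lambda=\lambda_\delta$ solve
\[
\lambda''=3\tau_-^4e^{2\lambda},\qquad\lambda(-1)=\overline\lambda(-1),\qquad\lambda'(-1)=\overline\lambda'(-1).
\]
By comparison, $\lambda\leq\overline\lambda$ on $[-1,0]$. Hence $\lambda$ exists on $[-1,\infty)$, is convex and of class $C^5$, and is affine on $[0,\infty)$ with some slope $s_\delta>0$. As $\delta\to0$, we have $\lambda\to-3\log|\tau|$ smoothly on compact subsets of $[-1,0)$. By convexity, $s_\delta\to\infty$.

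The metric $e^{2\lambda}(d\tau^2+d\theta^2)$ has $K=-3\tau_-^4$. Since $e^{-2\lambda}\geq\tau_-^6$, formula \eqref{eq-product} shows that its product with a line has
\[
Q=18\,\tau_-^2e^{-2\lambda}-\frac{81}8\tau_-^8\geq\frac{63}8\tau_-^8\geq0 .
\]
Now set $\omega_\delta(t)=\lambda\big((t-t_0)/s_\delta-1\big)-\lambda(-1)$. The metric $\sigma_\delta$ is locally homothetic to the previous one, which gives (1). Properties (2) and (3) follow from what was said about $\lambda$ and $s_\delta$.
\end{proof}

The third piece closes the plane. Let $\Sp^2_R$ be the round sphere of radius $R$, with geodesic polar coordinates $(r,\theta)$ about a pole.

\begin{lemma}\label{lem-cap}
Let $r_0>0$. For large $R$ there are smooth metrics $g^R$ with $Q=0$ on $(\Sp^2_R\cap\{r\geq r_0\})\times\R$ which are invariant under rotations in $\theta$ and translations in $z\in\R$. As $R\to\infty$, they converge smoothly to $dr^2+r^2d\theta^2+dz^2$ on every bounded range of $r$.
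\end{lemma}

\begin{proof}
Let $p\in\Sp^2\subset\R^3$ be the pole. Off the ray $[0,\infty)p$, define
\[
G(x)=\int_0^\infty\big(|x|+s-|x-sp|\big)s^{-3/2}ds,\qquad Y(x)=\int_0^\infty\Big(\frac1s-\frac1{|x-sp|}\Big)s^{1/2}ds .
\]
Both functions are biharmonic, homogeneous of degree $1/2$, and invariant under rotations about $p$. By the triangle inequality,
\[
0\leq|x|+s-|x-sp|\leq2\min\{|x|,s\}.
\]
Thus $G$ extends continuously to $\Sp^2$ and is positive there except at $-p$. On the other hand, $Y(-p)=\pi>0$.

Identify $\Sp^2_R$ with $\Sp^2$ by dilation. For each $R$ we can choose $\ve_R>0$ so small that
\[
u_R:=(G+\ve_RY)/G(p)>0\quad\text{and}\quad\ve_R|Y|\leq1/R\quad\text{on }\Sp^2_R\cap\{r\geq r_0/2\}.
\]
The cylinder $\Sp^2_R\times\R$ is isometric to $(\R^3\setminus\{0\},R^2|x|^{-2}g_E)$. Hence $g^R:=u_R^{-4}(g_{\Sp^2_R}+dz^2)$ is a constant multiple of $(G+\ve_RY)^{-4}g_E$, and it has $Q=0$.

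As $R\to\infty$, the continuity of $G$ at $p$ gives $u_R\to1$ uniformly on bounded ranges of $r\geq r_0/2$. Each $u_R$ lies in the kernel of the Paneitz operator of $g_{\Sp^2_R}+dz^2$, and these metrics converge smoothly to the flat one. Interior elliptic estimates give smooth convergence of $u_R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-three}]
By a theorem of Myers \cite{Myers} and Thurston's hyperbolization theorem \cite{Thurston}, every closed, connected three-manifold contains a null-homotopic knot whose complement carries a complete hyperbolic metric of finite volume. Such a knot in $M$ has a solid torus neighborhood. The end of its complement is a cusp
\[
[t_0,\infty)\times\R^2/\Lambda\quad\text{with the metric}\quad t^{-2}(dt^2+d\theta^2+dz^2).
\]
After a rotation of $(\theta,z)$ and a dilation of $(t,\theta,z)$, the lattice $\Lambda$ is generated by the meridian $(2\pi,0)$ and a vector $(\theta_0,z_0)$ with $z_0\neq0$. All metrics below are invariant under translations in $\theta$ and $z$, so they descend to the quotient.

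\smallskip
\noindent\textbf{Step 1: opening the cusp.} On the cusp consider $u_j^{-4}(\sigma_\delta+dz^2)$. If $j$ is large and $\delta$ is small, this metric is $C^4$-close to the hyperbolic one on $[t_0,t_0+1]$. Interpolation by a fixed cut-off function then keeps $Q>0$ there. Fix such a $j$.

Outside a bounded interval $u_j$ is constant. On that interval, the coefficients of $\PP^0_{\sigma_\delta+dz^2}$ converge to those of the flat bilaplacian. So Lemmas \ref{lem-flatten} and \ref{lem-flare} give, for small $\delta$ and all $t\geq t_0$,
\[
\PP_{\sigma_\delta+dz^2}\,u_j\leq\PP^0_{\sigma_\delta+dz^2}\,u_j\leq u_j''''+o(1)\sum_{i=1}^4|u_j^{(i)}|\leq0 .
\]
We have obtained a $C^5$ metric $g_\infty$ with $Q\geq0$ on the knot complement, which is hyperbolic on an open set. After scaling $g_\infty$ by a constant, its end is the quotient of $\{r\geq r_0\}$ with the flat metric $dr^2+r^2d\theta^2+dz^2$.

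\smallskip
\noindent\textbf{Step 2: filling in the knot.} On $Z:=\{r_0\leq r\leq r_0+1\}$ we interpolate by a fixed cut-off function between $g_\infty$ and the metric $g^R$ of Lemma \ref{lem-cap}, and we use $g^R$ for $r\geq r_0+1$. The quotient of the cap by the screw motion $(\theta_0,z_0)$ is a solid torus in which the meridian bounds a disc. Thus we obtain $C^5$ metrics $g_R$ on $M$. They satisfy $Q_{g_R}\geq0$ outside $Z$.

Let $\Omega$ be the complement of $\{r\geq r_0+2\}$. It does not depend on $R$, and $g_R\to g_\infty$ in $C^5(\overline\Omega)$. In particular $Q_{g_R}\to0$ uniformly on $Z$.

\smallskip
\noindent\textbf{Step 3: removing the error.} Let $O$ be a small ball with closure in the hyperbolic part, and let $\zeta$ be given by Lemma \ref{lem-barrier} for $\Omega$, $O$, and $g_\infty$. Fix $\ve>0$ so small that $\ve\zeta<1$ and $\ve\PP_{g_\infty}\zeta+Q_{g_\infty}>0$ on $\overline O$. For large $R$ we have $\PP_{g_R}\zeta\geq0$ on $M\setminus O$. On $Z$, this function has a positive lower bound independent of $R$. Hence, for large $R$,
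\[
\ve\PP_{g_R}\zeta+Q_{g_R}\geq0\quad\text{on }M,
\]
with strict inequality on $O$. By \eqref{eq-conf}, the metric $e(\ve\zeta)^2g_R$ satisfies the hypothesis of Lemma \ref{lem-spread}, which concludes the proof.
\end{proof}

\section{Long necks and proof of the main result for $n\neq2m$}

In higher dimensions we use a cylinder that fits into a coordinate ball.

\begin{lemma}\label{lem-N}
For $n\geq5$ there is a closed manifold $(N^{n-1},g_N)$ with $\Ric=-(n-2)g_N$ such that $N\times\R$ is diffeomorphic to an open subset of $\R^n$. It is a Riemannian product, and one factor is a surface $\Sigma$ of genus two.
\end{lemma}

\begin{proof}
The manifold $\Sigma\times\R$ embeds in $\R^3$, so by induction $\Sigma^j\times\R$ embeds in $\R^{2j+1}$. For odd $n$ we take $N=\Sigma^{(n-1)/2}$.

For even $n$, let $N_0$ be a closed, orientable, hyperbolic three-manifold. By Hirsch's theorem \cite{Hirsch} it embeds in $\R^5$. The normal bundle is an oriented plane bundle with zero Euler class, so it is trivial. Hence $N_0\times\R^{n-3}$ embeds in $\R^n$, and we take $N=N_0\times\Sigma^{(n-4)/2}$.

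In both cases we scale the hyperbolic metric of each factor so that its Ricci curvature is $-(n-2)$.
\end{proof}

The next formula is closely related to the factorization of Case and Malchiodi \cite{CM}.

\begin{lemma}\label{lem-neck}
On $(N\times\R,g_N+dt^2)$, the GJMS operator acts on functions of $t$ as
\begin{equation}\label{eq-neck}
\PP=(-1)^m\prod_{j=0}^{m-1}\big(\partial_t^2+(c+2j)^2\big).
\end{equation}
If $n=2m$, then this metric has $Q=0$.
\end{lemma}

\begin{proof}
By translation invariance it suffices to consider $|t|<\pi/2$. There $(g_N+dt^2)/\cos^2t$ is Einstein with Ricci curvature $-(n-1)$. For such a metric, $Q$ is a universal constant and $\PP$ is a universal polynomial in the Laplacian \cite{Gover,FG}. By conformal covariance, neither assertion depends on $N$, and we may replace $N$ by hyperbolic space.

Write points of $\R^n$ as $(y,\varrho\cos t,\varrho\sin t)$. Then $\varrho^{-2}g_E=\varrho^{-2}(dy^2+d\varrho^2)+dt^2$ is the metric in question, and
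\[
\PP e^{i\mu t}=\varrho^{c+2m}(-\Delta)^m\big(\varrho^{-c}e^{i\mu t}\big)=\prod_{j=0}^{m-1}\big(\mu^2-(c+2j)^2\big)e^{i\mu t}.
\]
This is \eqref{eq-neck}. If $c=0$, then $Q=-\varrho^n(-\Delta)^m\log\varrho=0$.
\end{proof}

\begin{proposition}\label{prop-neck}
If $n\geq5$ and $n\neq2m$, then $M$ carries a metric with $(-1)^mc\,Q>0$.
\end{proposition}

\begin{proof}
None of the numbers $c+2j$ vanishes, so \eqref{eq-neck} gives $(-1)^m\PP=\sum_{i=0}^md_i\partial_t^{2i}$ with all $d_i>0$. Let $\vp_0(t)=\exp(-1/(1-t^2))$ for $|t|<1$ and $\vp_0(t)=0$ otherwise. There is $\delta>0$ such that $\vp_0,\vp_0'',\dots,\vp_0^{(2m)}$ are all positive for $1-\delta<|t|<1$. For $|t|\leq1-\delta$, the function $\vp_0$ has a positive lower bound. Therefore $\vp(t)=\vp_0(t/L)$ satisfies
\[
(-1)^m\PP\vp=\sum_{i=0}^md_iL^{-2i}\vp_0^{(2i)}(t/L)>0\quad\text{for }|t|<L
\]
when $L$ is large.

By Lemma \ref{lem-N}, there is a metric $g$ on $M$ that contains an isometric copy of $N\times[-L,L]$. Extend $\vp$ by zero. Apply Lemma \ref{lem-barrier} with $\Omega=M$ and $\overline O\subset N\times(-L,L)$. For a large constant $C$, the positive function $u=\zeta+C\vp$ satisfies $(-1)^m\PP_gu>0$ on all of $M$. We conclude by \eqref{eq-conf-u}.
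\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} in cases {\rm(1)--(3)}]
If $n=3$, then Proposition \ref{prop-three} gives a metric with $Q>0$. In the other cases $n\geq5$ and $(-1)^mc>0$, so Proposition \ref{prop-neck} gives one. Now apply Theorem \ref{thm-tri}.
\end{proof}

\section{Application to the critical $Q$-curvature}

Finally, let $n=2m\geq4$, so that $c=0$ and $\PP_g=\PP_g^0$. To pass from positive total $Q$-curvature to positive $Q$-curvature, we need to remove the non-constant functions from the kernel of $\PP_g$. This rests on one more computation with plane waves.

For $\xi$ and $H$ as in Lemma \ref{lem-wave} and $\eta\in\R^n$, let $\Theta(\xi,H,\eta)$ be the coefficient of $\ve^2$ in the mean of $\mathcal E_g(\eta\cdot x,\eta\cdot x)$, where $g=g_E+\ve H\cos(\xi\cdot x)$. It is invariant under $O(n)$, and it is quadratic in $H$ and in $\eta$.

\begin{lemma}\label{lem-Theta}
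For every $\eta\neq0$ there are $\xi$ and $H$ with $\Theta(\xi,H,\eta)\neq0$.
\end{lemma}

\begin{proof}
By invariance, it is enough to show that $\Theta\not\equiv0$. Take $\xi=e_1$ and $H=\diag(0,1,-1,0,\dots,0)$. For a periodic metric $g$ depending only on $x_1$, let $\mathcal M_g(\eta)$ be the mean of $\mathcal E_g(\eta\cdot x,\eta\cdot x)$. Its first variation at $g_E$ vanishes, because the linear terms carry $2m-2>0$ derivatives. So we may compute $\Theta$ with $g=\exp(\ve H\cos x_1)$. By the reflection symmetries, $g_r=\diag(e^{a_1},\dots,e^{a_n})$ with $a_i=a_i(r,x_1)$. Put $\nu=\sqrt{\det g_r}$.

Let $\eta\perp e_1$ and $v=e^{i\eta\cdot x}$. By \eqref{eq-energy}, the mean of $\sqrt{\det g}\;\overline v\,\PP_gv$ is $\mathcal M_g(\eta)+O(|\eta|^3)$ as $\eta\to0$. In \eqref{eq-defP} we have $U=v(1+U_1)$, where $U_1=U_1(r,x_1)=O(|\eta|^2)$, and
\[
\nu\,\overline v\,\mathcal BU=r^{n-1}\big(r^{1-n}\nu U_1'\big)'+\nu\Delta_{g_r}U_1-\nu g_r^{-1}(\eta,\eta)+O(|\eta|^4).
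\]
The first term on the right has no coefficient of $r^{n-2}$, and the second has mean zero. Hence
\begin{equation}\label{eq-M}
-\gamma_m\mathcal M_g(\eta)=\text{the mean of }[r^{n-2}]\big(\nu g_r^{-1}(\eta,\eta)\big).
\end{equation}

For $i\geq2$, the Ricci curvature of $g_+$ in the direction $\partial_i$ is $-\Delta_{g_+}(a_i/2-\log r)$. So $\Delta_{g_+}(a_2+a_3-2a_4)=O(r^n)$. The function $a_2+a_3-2a_4$ vanishes at $r=0$, and the indicial roots of $\Delta_{g_+}$ are $0$ and $n$. Therefore $a_2+a_3-2a_4=O(r^n)$. Together with \eqref{eq-phi} this gives, modulo $r^n$,
\[
\nu\big(e^{-a_2}+e^{-a_3}-2e^{-a_4}\big)=2\nu e^{-a_4}\big(\cosh(a_2-a_4)-1\big)=\ve^2\phi(r)^2\cos^2x_1+O(\ve^3).
\]
By \eqref{eq-M},
\[
\Theta(\xi,H,e_2)+\Theta(\xi,H,e_3)-2\Theta(\xi,H,e_4)=-\frac1{2\gamma_m}[r^{2m-2}]\phi^2 .
\]
By \eqref{eq-Vandermonde} with $b=1-m$ and $j=m-1$, the right-hand side is a non-zero multiple of $(-m)_{m-1}\neq0$.
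\end{proof}

\begin{proposition}\label{prop-kernel}
Let $n=2m\geq4$. The metrics for which $\ker\PP_g$ consists of the constants are dense in the $C^\infty$ topology.
\end{proposition}

\begin{proof}
In a given non-empty open set of metrics, choose $g$ minimizing $\dim\ker\PP_g$. Let $v\in\ker\PP_g$. For a symmetric tensor $h$, write
\[
\frac{d\mu_{g+\ve h}}{d\mu_g}\,\PP_{g+\ve h}=\PP_g+\ve A_1+\ve^2A_2+O(\ve^3).
\]
These operators are self-adjoint on $L^2(d\mu_g)$. By minimality, all their eigenvalues near $0$ vanish for small $\ve$. The spectral projection thus gives a smooth family $v+\ve v_1+O(\ve^2)$ in their kernels. Expanding in $\ve$, we find
\[
\PP_gv_1=-A_1v,\qquad\langle A_2v,v\rangle=-\langle A_1v,v_1\rangle .
\]
Since $A_1v$ is orthogonal to $\ker\PP_g$, elliptic estimates imply
\begin{equation}\label{eq-second}
|\langle A_2v,v\rangle|\leq C\|A_1v\|_{H^{-m}}^2,
\end{equation}
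with $C$ independent of $h$.

Now take $h=B\cos(k\psi)$, where $B$ is supported in a chart, $d\psi\neq0$ there, $\tr_gB=0$, and $B(\nabla\psi,\cdot)=0$. Then $A_1v$ is a sum of terms $k^jbe^{\pm ik\psi}$ with $j\leq2m-1$. For $j=2m-1$, the coefficient is an orthogonally invariant polynomial in $d\psi$, $B$, and $dv$, which is linear in $B$ and in $dv$. Every such contraction contains $\tr_gB$ or $B(\nabla\psi,\cdot)$, so it vanishes. By \eqref{eq-nonstat}, the right-hand side of \eqref{eq-second} is $O(k^{2m-4})$.

On the other hand, we expand \eqref{eq-energy} as in the proof of Lemma \ref{lem-osc}. The leading terms are those in which $2m-2$ derivatives fall on the cosines, and so
\[
k^{2-2m}\langle A_2v,v\rangle\to\int_M\Theta(d\psi,B,dv)\,d\mu_g .
\]
Thus this integral vanishes. As $B$ may be multiplied by any smooth function, the integrand vanishes pointwise. At a given point, the pair $(d\psi,B)$ can take any admissible value. Lemma \ref{lem-Theta} now yields $dv=0$.
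\end{proof}

Suppose that some metric has $\int_MQ_g\,d\mu_g>0$. This is an open condition, so we may assume that $\ker\PP_g=\R$. Then there is $v$ such that $\PP_gv+Q_g$ is a positive constant. By \eqref{eq-conf} and Theorem \ref{thm-tri}, we conclude that for $n=2m\geq 4$
\begin{equation}\label{eq-criterion}
\text{case (i) occurs}\quad\Longleftrightarrow\quad\sup_g\int_MQ_g\,d\mu_g>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-four}]
Combine \eqref{eq-criterion} with the Gauss--Bonnet formula
\[
\int_MQ_g\,d\mu_g=8\pi^2\chi(M)-\frac14\int_M|W_g|^2d\mu_g.\qedhere
\]
\end{proof}

For $n\geq6$ the supremum in \eqref{eq-criterion} is infinite. To see this, we let the conformal structure of the factor $\Sigma$ in Lemma \ref{lem-N} oscillate along the neck. For the second variation of the total $Q$-curvature at closed Einstein manifolds, compare Matsumoto \cite{Matsumoto}.

\begin{lemma}\label{lem-block}
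Let $n=2m\geq6$. There is a metric on $N\times\R$ which equals $g_N+dt^2$ outside a compact set and has positive total $Q$-curvature.
\end{lemma}

\begin{proof}
Let $H\not\equiv0$ be the real part of a holomorphic quadratic differential on $\Sigma$, pulled back to $N$. It is trace-free and divergence-free, and it preserves the equation $\Ric=-(n-2)g_N$ to first order. For $\vp\in C_c^\infty(\R)$, put $g_\ve=g_N+dt^2+\ve\vp(t)H$.

We use the obstruction tensor $\mathcal O_g$. Up to a non-zero constant, it is the trace-free tangential part of $r^{2-n}(\Ric(g_+)+ng_+)$ at $r=0$. By a theorem of Graham and Hirachi \cite{GH},
\[
\frac d{d\ve}\int Q_{g_\ve}\,d\mu_{g_\ve}=c_n\int\langle\mathcal O_{g_\ve},\partial_\ve g_\ve\rangle\,d\mu_{g_\ve},\qquad c_n\neq0 .
\]
It applies here because we may replace $\R$ by a long circle.

The Poincar\'e metric of $g_N+dt^2$ is the exact Einstein metric
\[
g_+=\frac{dr^2+(1-r^2/4)^2dt^2}{r^2}+F^2g_N,\qquad F=\frac{1+r^2/4}r .
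\]
So $\mathcal O_{g_\ve}=0$ at $\ve=0$. For $U=U(r,t)$, the tensor $UF^2H$ is trace-free and divergence-free for $g_+$. On such tensors, the linearization of $\Ric+ng$ at $g_+$ is $\frac12\nabla^*\nabla$ plus a term of order zero. It annihilates $F^2H$, by our choice of $H$. Moreover, $F^2H$ is parallel in the directions $\partial_r$ and $\partial_t$. Hence the linearization sends $UF^2H$ to
\[
-\tfrac12(\Delta_{g_+}U)F^2H=-\tfrac12r^2(\mathcal BU)F^2H .
\]
Take $U$ as in \eqref{eq-defP} with $v=\vp$. Then $UF^2H$ solves the linearized Einstein equation modulo $O(r^{n-2})$. By the uniqueness of the formal expansion, the derivative of $\mathcal O_{g_\ve}$ at $\ve=0$ is a non-zero constant multiple of $(\PP\vp)H$. Since $g_N+dt^2$ has $Q=0$, we obtain
\[
\int Q_{g_\ve}\,d\mu_{g_\ve}=C\ve^2\int_\R\vp\,\PP\vp\,dt+O(\ve^3),
\]
where $C\neq0$ does not depend on $\vp$.

By \eqref{eq-neck}, the Fourier symbol of $\PP$ on functions of $t$ is $\prod_{j=0}^{m-1}(\mu^2-4j^2)$, which changes sign at $\mu=2$. So we can choose $\vp$ for which the coefficient of $\ve^2$ is positive, and then take $\ve$ small.
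\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} in case {\rm(4)}]
Choose a metric on $M$ that contains an isometric copy of $N\times[-1,1]$. Lengthen this neck and insert $j$ disjoint copies of the perturbation from Lemma \ref{lem-block}. The manifold is unchanged, while the total $Q$-curvature increases by $j$ times a positive constant. For large $j$ it is positive, and \eqref{eq-criterion} completes the proof.
\end{proof}

\end{document}
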